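\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title[Exponential mixing for contracting Lorenz flows]{Exponential mixing and a logarithm law at the singularity for contracting Lorenz flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the contracting Lorenz flow has exponential decay of correlations at every Rovella parameter. More generally, we give a necessary and sufficient condition for a transitive contracting Lorenz flow with negative Schwarzian derivative to mix exponentially, and we exhibit one that is not mixing. As an application we obtain a logarithm law, with an explicit exponent, for the hitting time of the singularity.
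\end{abstract}
\maketitle

\section{Introduction}

The decay of correlations of a dynamical system measures how quickly it forgets its initial state. For a flow it is natural to study first the return map to a cross-section. This map does not see the return times, however, and it may mix exponentially while the flow does not mix at all. The rate of mixing of the flow is a separate problem.

We study this problem for the \emph{contracting Lorenz flows} of Rovella \cite{Ro}. He considered families $X_a$ of perturbations of a geometric model, and found a set $E$ of positive measure, the \textbf{Rovella parameters}, for which $X_a$ has an attractor. For $a\in E$, exponential decay of correlations was proved for the one dimensional quotient map by Metzger \cite{Me} and Alves and Soufi \cite{AS}, and for the two dimensional Poincar\'e map by Galatolo, Nisoli and Pacifico \cite{GNP}. Later work on the flow treats, among other things, statistical stability \cite{Ar} and dimension \cite{RV}. We know of no previous rate of mixing for these flows. In contrast, the classical Lorenz flow is known to be mixing \cite{LMP}, and exponentially so \cite{AM}.

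We say that a flow $X^t$ with invariant probability $\mu$ has \emph{exponential decay of correlations} if for each $\alpha\in(0,1]$ there are $C,\gamma>0$ such that
\begin{equation}\label{eq:decay}
\Big|\int f\cdot(g\circ X^t)\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le Ce^{-\gamma t}\|f\|_{C^\alpha}\|g\|_{C^\alpha}
\end{equation}
for all $t\ge0$ and all $\alpha$-H\"older $f,g:\R^3\to\R$.

\begin{maintheorem}\label{A}
For every Rovella parameter $a\in E$, the flow $X_a^t$ has exponential decay of correlations with respect to its SRB measure.
\end{maintheorem}

No parameter is excluded, and no genericity or non-resonance condition is needed. Theorem \ref{A} follows from a characterization of exponential mixing in the class of contracting Lorenz flows defined in Section \ref{s:flow}. As in Rovella's setting, these flows have a smooth strong stable foliation and a quotient map with negative Schwarzian derivative.

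Let $T$ be the quotient map, defined on $I=[-1/2,1/2]$ with a discontinuity at $0$, and let $\tau$ be the return time. We consider the \emph{Collet--Eckmann} and \emph{exponential shrinking} conditions:
\begin{itemize}
\item[(CE)] the orbits of $\pm1/2$ avoid $0$, and $|(T^n)'(\pm1/2)|\ge c\lambda^n$ for some $c>0$, $\lambda>1$ and all $n$;
\item[(ES)] there are $C>0$ and $\theta<1$ such that, for all $n$, every interval of continuity of $T^n$ has length at most $C\theta^n$.
\end{itemize}
We call the flow \emph{exceptional} if there is an open interval $K\ni0$ with the following two properties. The first return map $T_K$ of $T$ to $K$ maps each component $K_\pm$ of $K\setminus\{0\}$ diffeomorphically onto $K$, by a single iterate of $T$. The corresponding return time $\tau_K$ of the flow satisfies
\begin{equation}\label{eq:exc}
\tau_K=\Psi\circ T_K-\Psi+t_\pm\quad\text{on }K_\pm
\end{equation}
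for some $\Psi\in C^1(K)$ and constants $t_\pm$. The first property forces both critical orbits of $T$ to be finite.

\begin{maintheorem}\label{B}
Let $X^t$ be a contracting Lorenz flow.
\begin{enumerate}
\item If \textup{(ES)} holds, then $X^t$ has a unique SRB measure. It has exponential decay of correlations if and only if the flow is not exceptional.
\item If $T$ is transitive and $X^t$ has an SRB measure with exponential decay of correlations, then \textup{(ES)} holds.
\item \textup{(CE)} implies \textup{(ES)}.
\end{enumerate}
\end{maintheorem}

Thus, for transitive $T$, \emph{there is an exponentially mixing SRB measure if and only if \textup{(ES)} holds and the flow is not exceptional}. In particular, (CE) together with one infinite critical orbit suffices, without any slow recurrence assumption. The exception does occur: Example \ref{ex} shows that the unperturbed geometric model can fail to be mixing.

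Next we consider hitting times. Put
\[
\mathsf t_r(p,p_0)=\inf\{t\ge0:X^t(p)\in B_r(p_0)\},\qquad
d_\mu(p_0)=\lim_{r\to0}\frac{\log\mu(B_r(p_0))}{\log r}.
\]
In \cite{GNP} it is shown, for $a\in E$, that $\mathsf t_r$ scales with exponent $d_\mu(p_0)-1$ at the \emph{regular} points where $d_\mu$ exists. We treat the singularity $\sigma$. Write $\lambda_2<\lambda_3<0<\lambda_1$ for its eigenvalues and $s=-\lambda_3/\lambda_1$.

\begin{maintheorem}\label{C}
Let $X^t$ be a contracting Lorenz flow which satisfies \textup{(CE)} and is not exceptional, for instance $X_a^t$ with $a\in E$. Then $d_\mu(\sigma)$ exists, and for $\mu$-almost every $p$
\[
\lim_{r\to0}\frac{\log\mathsf t_r(p,\sigma)}{-\log r}=d_\mu(\sigma)=1+\frac1s.
\]
\end{maintheorem}

The analytic input is a theorem of Ara\'ujo and Melbourne \cite{AM} on expanding semiflows, which builds on \cite{Dl,BV,AGY}. The main work is to construct such a semiflow and to decide when it satisfies their non-integrability condition. For expanding Lorenz maps, the logarithmic singularity of $\tau$ was used to exclude cohomological equations in \cite{LMP,AV,AMV}. In the contracting case this singularity can be a coboundary, and we determine when that happens.

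The one dimensional arguments adapt ideas from smooth dynamics. These are backward contraction \cite{BRSS} (see \cite{CD} for Lorenz maps), binding without slow recurrence \cite{BLS}, and the counting of bad pull-backs \cite{PR}. For smooth interval maps, the equivalence of exponential shrinking with exponential mixing of the map is due to Rivera-Letelier \cite{RL}.

\subsection{Organization of the text}
Section \ref{s:flow} describes the flows. Section \ref{s:map} shows that (CE) implies (ES). In Section \ref{s:ind} we build an induced map and recall the result of \cite{AM}, whose last hypothesis is examined in Section \ref{s:uni}. Theorems \ref{A} and \ref{B} are proved in Section \ref{s:decay}, and Theorem \ref{C} in Section \ref{s:log}. The local estimates near the singularity are collected in Section \ref{s:app}.

\section{The contracting Lorenz flow}\label{s:flow}

Throughout, $C$ and $c$ are positive constants which may change from line to line, $\asymp$ means equality up to such factors, and $|A|=\Leb(A)$.

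Let $X$ be a $C^\infty$ vector field on $\R^3$, which we may take compactly supported. We call $X^t$ a \emph{contracting Lorenz flow} if the following conditions hold.
\begin{itemize}
\item[(L1)] $X$ has a singularity $\sigma$ with eigenvalues satisfying $-\lambda_2>-\lambda_3>\lambda_1>0$. Thus $s>1$.
\item[(L2)] There is a cross-section $\Sigma$ with $C^3$ coordinates $(x,y)\in I\times I$. The segment $x=0$ flows into $\sigma$, and both unstable separatrices of $\sigma$ return to $\Sigma$. For $x\ne0$ the first return map is $F(x,y)=(T(x),G(x,y))$, with $\sup|G|<1/2$.
\item[(L3)] Near the closure of $\bigcup_{t\ge0}X^t\Sigma$ there is an invariant $C^3$ foliation by curves. The segments $\{x\}\times I$ and the local strong stable manifold of $\sigma$ are pieces of leaves, and $\operatorname{diam}X^t(\{x\}\times I)\le Ce^{-ct}$ for $t\geq0$. The return time is thus a function $\tau(x)\ge\tau_0>0$.
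\item[(L4)] On each of $[-1/2,0)$ and $(0,1/2]$ the map $T$ is $C^3$, with $T'\neq0$ and negative Schwarzian derivative. The limits $T(0^\pm)$ are the two endpoints of $I$.
\end{itemize}
For $a\in E$, the field $X_a$ has these properties, it satisfies (CE), and the orbits of $\pm1/2$ are dense in $I$. See \cite{Ro}, and the account in \cite[Section 2]{GNP}, in particular items (C2), (C4) and (C5). We use nothing else about $E$.

The next lemma is proved in Section \ref{s:app}.

\begin{lemma}\label{l:local}
We have $|T'(x)|\asymp|x|^{s-1}$ and $|T''(x)/T'(x)|\le C/|x|$. Moreover $\tau(x)=-\lambda_1^{-1}\log|x|+O(1)$, and $x\tau'(x)\to-1/\lambda_1$ as $x\to0$.
\end{lemma}

Put $M=\max(2,\sup|T'|)$. An \emph{$n$-cylinder} is a component of the set of $x\in\operatorname{int}I$ with $T^jx\ne0$ for $0\le j<n$. An \emph{inverse branch} of order $n=n(h)$ is a diffeomorphism $h$ from an open interval $J$ into an $n$-cylinder, with $T^n\circ h=\mathrm{id}$. Its flight time is
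\[
R_h=\sum_{0\le j<n(h)}\tau\circ T^j\circ h .
\]
By (L4), $|h'|^{-1/2}$ is concave. This gives the Koebe estimate
\begin{equation}\label{eq:koebe}
|h''(x)/h'(x)|\le 2/\dist(x,\partial J).
\end{equation}
A \emph{homterval} is an open interval contained in an $n$-cylinder for every $n$. There are none under (ES).

\begin{lemma}\label{l:open}
Suppose that $T$ has no homtervals. Let $O\subset\operatorname{int}I$ be open and nonempty, with $T(O\setminus\{0\})\subset O$. Then $0\in O$. If $K$ is the component of $O$ containing $0$, the first return map to $K$ is, on each component $K_\pm$ of $K\setminus\{0\}$, a single iterate of $T$ and a diffeomorphism onto its image.
\end{lemma}

\begin{proof}
An interval in $O\setminus\{0\}$ is mapped diffeomorphically into a component of $O$. Not being a homterval, it eventually lands in a component containing $0$.
\end{proof}

Let $\nu$ be an ergodic absolutely continuous $T$-invariant probability with $\int\log|T'|\,d\nu>0$. By Lemma \ref{l:local}, $\tau\in L^1(\nu)$. Since $F$ contracts the vertical segments, $\nu$ has a unique $F$-invariant lift. The normalized suspension $\mu$ of this lift is what we call an \emph{SRB measure}. For $a\in E$ it is the measure considered in \cite{GNP}.

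We will use the following test functions. For an interval $J\subset I$ of small length $\delta$, let
\[
B_J=\{X^t(x,y):x\in J,\ y\in I,\ 0<t<\delta\}.
\]
A product of bump functions of $x$, $y$ and $t$, the second equal to $1$ on the range of $G$, gives a function $f_J\ge0$ supported in $B_J$ with
\begin{equation}\label{eq:test}
\|f_J\|_{\mathrm{Lip}}\le C/\delta,\qquad\int f_J\,d\mu\ge c\,\delta\,\nu(\text{middle third of }J).
\end{equation}

\begin{example}\label{ex}
In the geometric model of \cite[Section 2]{GNP}, take $s=2$ and full branches, and let the passage outside the linear region take a constant time $t_0$. Then
\[
T(x)=\operatorname{sgn}(x)\big(\tfrac12-4x^2\big),\qquad\tau(x)=t_0-\lambda_1^{-1}\log|x|,
\]
and (CE) holds. Put $\Psi(x)=-(2\lambda_1)^{-1}\log(\frac14-x^2)$. The identity $\frac14-T(x)^2=16x^2(\frac14-x^2)$ gives
\[
\tau=\Psi\circ T-\Psi+t_*,\qquad t_*=t_0+\lambda_1^{-1}\log4.
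\]
So the flow is exceptional. The function $X^t(x,y)\mapsto\exp(2\pi i(t+\Psi(x))/t_*)$ is well defined almost everywhere and is a nonconstant eigenfunction. Hence the SRB measure is not even weakly mixing.
\end{example}

\section{The one dimensional map under the Collet--Eckmann condition}\label{s:map}

In this section we assume (CE) and prove (ES). For $v\in\partial I$ write $D_n(v)=|(T^n)'(v)|$. By Lemma \ref{l:local},
\begin{equation}\label{eq:D}
D_{n+1}(v)\asymp D_n(v)\,|T^nv|^{s-1}.
\end{equation}

\begin{lemma}\label{l:mane}
For each $\delta>0$ there are $c_\delta>0$ and $\lambda_\delta>1$ such that $|(T^n)'(x)|\ge c_\delta\lambda_\delta^n$ whenever $x,\dots,T^{n-1}x\notin(-\delta,\delta)$.
\end{lemma}

\begin{proof}
Suppose that $p$ has period $q$ and $|(T^q)'(p)|\le1$. By (CE), $p\notin\partial I$. Let $g=T^{2q}$ on the $2q$-cylinder of $p$. Since $(g')^{-1/2}$ is strictly convex, $0<g'<1$ between $p$ and one endpoint $e$ of the cylinder. The one-sided limit $g(e)$ is therefore attracted to $p$. But it lies on the orbit of an endpoint of $I$, which contradicts (CE).

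So all periodic points are hyperbolic repelling. Modify $T$ inside $(-\delta/2,\delta/2)$ to obtain a $C^2$ interval map. By Ma\~n\'e's theorem \cite{Ma}, a compact invariant set of such a map is uniformly expanding if it has no critical point and all its periodic points are hyperbolic repelling. Apply this to the set of points that never enter $(-\delta,\delta)$. The estimate for finite orbit segments follows by compactness.
\end{proof}

For an $n$-cylinder $Z$, write $Z(\Delta)=Z\cap T^{-n}(-\Delta,\Delta)$.

\begin{lemma}\label{l:block}
There are $\delta_0,c_0>0$ with the following property. Let $Z$ be an $n$-cylinder and $\Delta\le\delta_0$, and suppose that $T^nZ\not\supset[-2\Delta,2\Delta]$. Then either
\begin{itemize}
\item[(a)] $|(T^n)'|\ge c_0$ on $Z(\Delta)$, or
\item[(b)] $T^kZ(\Delta)\subset(-e^{-4}\Delta,e^{-4}\Delta)$ for some $0\le k<n$.
\end{itemize}
\end{lemma}

\begin{proof}
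Assume that $W=Z(\Delta)$ is nonempty. Let $Z_j$ be the $(n-j)$-cylinder containing $T^jZ$, and let $H_j=T^{n-j}Z_j$. Then $H_0\subset\dots\subset H_n=\operatorname{int}I$. Take the largest $j$ with $H_j\not\supset[-2\Delta,2\Delta]$.

The image of a branch of $T$ is bounded by an endpoint of $I$ and by $Tv$, where $v\in\partial I$ is the outer endpoint of that branch. Hence $TZ_j$ is obtained by cutting $Z_{j+1}$ at such a point $Tv$, and $v$ is an endpoint of $Z_j$. Up to a reflection,
\[
H_j=(\xi,\xi'),\qquad\xi=T^{n-j}v\in[-2\Delta,\Delta),\qquad\xi'>2\Delta.
\]
Suppose that $j\ge1$ and that the branch containing $T^{j-1}Z$ maps its outer endpoint $v'$ to $v$. Then this branch is onto, and the same description holds with $(j-1,v')$ in place of $(j,v)$. We make this replacement as long as possible, and then put $m=n-j$.

Let $h:H_j\to Z_j$ be the inverse of $T^m$. By concavity, $|h'|^{-1/2}$ is at least a quarter of its value at $\xi$ throughout $[\xi,\Delta]$. Thus $|h'|\le16/D_m(v)$ there. If $j=0$, this gives (a).

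If $j\ge1$, then by \eqref{eq:D} the set $T^jW$ lies within distance
\[
48\Delta/D_m(v)\le C\Delta^s/D_{m+1}(v)
\]
of $v$. For small $\delta_0$, this forces $v$ to be an endpoint of the image of the branch containing $T^{j-1}Z$. By the choice of $j$, it is the limit of this branch at $0$. Hence $T^{j-1}W$ lies within $C\Delta D_{m+1}(v)^{-1/s}$ of $0$. Finally $0<|T^mv|\le2\delta_0$, so $m$ is large when $\delta_0$ is small. Now (CE) gives (b).
\end{proof}

\begin{lemma}\label{l:lip}
There are $A>0$ and $\kappa\in(0,1)$ such that:
\begin{enumerate}
\item $|Z(\delta)|\le A\delta$ for every cylinder $Z$ and every $\delta>0$;
\item if $\delta\le\delta_0$ and the orbit of $x\in\operatorname{int}I$ first enters $(-\delta,\delta)$ at time $n$, then $|(T^n)'(x)|\ge\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction on the order $n$ of $Z$, with $A=e^4\max(2,1/\delta_0,2/c_0)$. The cases $n=0$ and $\delta\ge\delta_0$ are trivial. Otherwise let $\Delta$ be the least number in $[\delta,\delta_0]$ with $T^nZ\not\supset[-2\Delta,2\Delta]$, and let $\Delta=\delta_0$ if there is none. If $\Delta>\delta$, then $T^nZ\supset(-2\Delta,2\Delta)$. So in all cases \eqref{eq:koebe} gives
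\[
|Z(\delta)|/\delta\le e^4|Z(\Delta)|/\Delta.
\]
If $\Delta=\delta_0$, we are done. If not, Lemma \ref{l:block} applies. In case (a), $|Z(\Delta)|\le2\Delta/c_0$. In case (b), $|Z(\Delta)|\le Ae^{-4}\Delta$ by induction. This proves (1).

For (2), let $Z$ be the $n$-cylinder of $x$. Case (b) with $\Delta=\delta$ is impossible. So either (a) holds, or $T^nZ\supset[-2\delta,2\delta]$. In the latter case $|(T^n)'(x)|\ge2e^{-4}/A$, by (1) and \eqref{eq:koebe}.
\end{proof}

\begin{prop}\label{p:ES}
\textup{(CE)} implies \textup{(ES)}.
\end{prop}

\begin{proof}
For $x\ne0$, let $c_j=T^j(0^\pm)$, with the sign of $x$, and write $D_j=D_j(c_1)$. Define the binding time
\[
p(x)=\min\{j\ge1:|T^jx-c_j|\ge|c_j|/(2j^2)\}.
\]
For $j<p=p(x)$, the distortion of $T$ between $c_j$ and $T^jx$ is at most $\exp(C/j^2)$. Hence, for $1\le j\le p$,
\[
|T^jx-c_j|\asymp|x|^sD_{j-1},\qquad|(T^j)'(x)|\asymp|x|^{s-1}D_{j-1}.
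\]
It follows that $p$ is finite and $|x|\le C\lambda^{-p/s}$. Also $|x|^s\ge c|c_p|/(p^2D_{p-1})$, so by \eqref{eq:D}
\[
|(T^p)'(x)|\ge cp^{-2}\big(|c_p|^{s-1}D_{p-1}\big)^{1/s}\ge cp^{-2}\lambda^{p/s}.
\]
Since $p(x)\to\infty$ as $x\to0$, we can fix $\delta\le\delta_0$ and $\lambda_*\in(1,\lambda^{1/s})$ such that
\[
|(T^{p(x)})'(x)|\ge(2/\kappa)\lambda_*^{p(x)}\qquad\text{for }0<|x|<\delta.
\]
Decrease $\lambda_*>1$ so that $\lambda_*\le\lambda_\delta$ and $\max(\kappa,c_\delta\lambda_\delta^l)\ge(\kappa/2)\lambda_*^l$ for all $l\ge0$.

Consider an orbit in $\operatorname{int}I$ which avoids $0$. Call time $0$ \emph{free}. If $t$ is free, the next free time is $t+1$ when $|T^tx|\ge\delta$, and $t+p(T^tx)$ otherwise. By Lemmas \ref{l:mane} and \ref{l:lip}, a stretch of length $l$ ending with an entry into $(-\delta,\delta)$ expands by at least $(\kappa/2)\lambda_*^l$. The factor $\kappa/2$ is recovered in the following binding period. Hence $|(T^t)'(x)|\ge c\lambda_*^t$ at every free time $t$.

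Now let $Z$ be an $n$-cylinder, and split it according to the last free time $t\le n$. On the part corresponding to $t$, the map $T^t$ is injective and expands by at least $c\lambda_*^t$. Its image lies within $C\lambda^{-(n-t)/s}$ of $0$, because $p(T^tx)>n-t$ when $t<n$. Therefore $|Z|\le C(n+1)\lambda_*^{-n}$.
\end{proof}

\section{Induced maps and a general result on semiflows}\label{s:ind}

We now assume only (ES). For an open interval $Y$, let $\widehat Y$ be the concentric open interval of three times the length. Once $Y$ is fixed, \eqref{eq:koebe} and (ES) show that every inverse branch $q$ defined on $\widehat Y$ satisfies
\begin{equation}\label{eq:contr}
|q'|\asymp|q(Y)|\le C\theta^{n(q)}\quad\text{on }Y.
\end{equation}

\begin{prop}\label{p:ind}
There are an open interval $Y$ and a countable family $\cH$ of inverse branches $h:\widehat Y\to Y$ such that the intervals $h(Y)$ partition $Y$ mod $0$, and:
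\begin{itemize}
\item[(a)] $|h'|\le1/2$ and $|h''/h'|\le C$ on $Y$;
\item[(b)] $\sum_{h\in\cH}e^{\eps n(h)}|h(Y)|<\infty$ for some $\eps>0$;
\item[(c)] $R_h\le Cn(h)$ and $|R_h'|\le C$ on $Y$.
\end{itemize}
Moreover, $T$ has a unique absolutely continuous invariant probability $\nu$. It is ergodic, it has positive Lyapunov exponent, and its density is bounded below near $0$.
\end{prop}

\begin{proof}
\emph{Step 1: a Markov map.} Fix $L$ with $4^{1/L}\theta<1$. Let $\cQ$ be a partition mod $0$ of $I$ into open intervals of equal length $\ell$, and put $b=5M^L\ell$. Take $\ell$ so small that $M^Lb$ is less than all the nonzero numbers $|T^j(0^\pm)|$, $1\le j\le L$. Here iterates of $0^\pm$ are one-sided limits.

We define \emph{active pieces} at time $n$. Each is an interval $\omega$ inside an $n$-cylinder, with $|T^n\omega|<b$. At time $0$ they are the elements of $\cQ$. Given an active $\omega$ at time $n$, \emph{cut} it in two at the preimage of $0$ if $0\in T^n\omega$. Let $\omega'$ be one of the one or two resulting intervals.
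\begin{itemize}
\item If $|T^{n+1}\omega'|<b$, then $\omega'$ is active at time $n+1$.
\item Otherwise we \emph{trim} $\omega'$. For each $Q\in\cQ$ with $\widehat Q\subset T^{n+1}\omega'$, the interval $\omega'\cap T^{-(n+1)}Q$ is stopped, with inducing time $n+1$. Two end pieces remain. Their images have length at most $2\ell$, and they are active at time $n+1$.
\end{itemize}

Along a nested sequence of active pieces, two trimmings are more than $L$ steps apart, because $2\ell M^L<b$. The same is true of two cuts. Indeed, $j\le L$ steps after a cut, the image of each half is an open interval of length less than $M^Lb$ with an endpoint at $T^j(0^\pm)$, so it does not contain $0$. Consequently
\begin{equation}\label{eq:count}
\#\{\text{active pieces at time }n\}\le C4^{n/L}.
\end{equation}
By (ES), their total length is exponentially small.

The stopped intervals thus define a map $\Phi_1$ almost everywhere on $I$, whose inducing time has an exponential tail. Each inverse branch of $\Phi_1$ is defined on some $\widehat Q$ and takes values in an element of $\cQ$. The same then holds for the iterates of $\Phi_1$. By \eqref{eq:koebe}, all these branches have distortion at most $e^2$ on $Q$.

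\emph{Step 2: full branches.} Consider the finite graph of transitions of $\Phi_1$ on $\cQ$, and choose $Y$ in a closed communicating class. We use normalized Lebesgue measure on $Y$ as a probability. Condition on any number of previous branches. By bounded distortion, the next inducing time has a uniformly exponential tail, and the probability of visiting $Y$ within $\#\cQ$ steps is bounded below.

So the first return to $Y$ takes more than $k$ steps with probability at most $Ce^{-ck}$. The total inducing time $N_k$ of $k$ steps satisfies $\EE e^{\eps N_k}\le C^k$ for small $\eps$. Taking $k$ to be a small multiple of $n$, we see that the first return map of $\Phi_1$ to $Y$ satisfies (b). By \eqref{eq:contr}, a power $\Phi_2$ of this return map satisfies (a) and (b).

\emph{Step 3: the flight time.} Let $h$ be an inverse branch of $\Phi_2$ and let $j<n(h)$. The branch $h_j=T^j\circ h$ is defined on $\widehat Y$ and omits $0$. So \eqref{eq:koebe} gives $|h_j'|\le C|h_j|$ on $Y$. Since $|\tau'(x)|\le C/|x|$, we get $|R_h'|\le Cn(h)$.

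To make this bound uniform, we induce once more. Let $n_1,n_2,\dots$ be the successive inducing times of a point under $\Phi_2$, and put
\[
V_0=0,\qquad V_m=\tfrac12V_{m-1}+n_m.
\]
By the chain rule and (a), the corresponding inverse branch $h$ of $\Phi_2^m$ has $|R_h'|\le CV_m$. Choose $\eps$ and $B$ so that, conditionally on the first $m-1$ branches, $\EE e^{\eps n_m}\le5/4$ and $\EE(n_me^{\eps n_m})\le B$. Let $m_*$ be the first $m\ge1$ with $V_m\le8B$.

If $m_*\ge m\ge2$, the conditional expectation of $e^{\eps n_m}V_m$ is at most $\frac58V_{m-1}+B\le\frac34V_{m-1}$. Hence
\[
\EE\big(e^{\eps(n_1+\dots+n_m)}V_m\,;\ m_*\ge m\big)\le B(3/4)^{m-1}.
\]
As $V_m\ge1$, the time $m_*$ is finite almost surely and $\EE e^{\eps(n_1+\dots+n_{m_*})}\le4B$. Let $\cH$ be the family of inverse branches of $\Phi=\Phi_2^{m_*}$. It satisfies (a), (b) and $|R_h'|\le C$. Lemma \ref{l:local} gives $\tau\le C-c\log|T'|$, and so $R_h\le Cn(h)+c\log|h'|\le Cn(h)$.

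\emph{Step 4: the measure.} By (a), $\Phi$ has an ergodic invariant probability $\nu_Y$ with density bounded above and below. Writing $n(x)=n(h)$ on $h(Y)$, we obtain an ergodic $T$-invariant probability
\begin{equation}\label{eq:nu}
\nu=\mathrm{const}\cdot\sum_{k\ge0}T^k_*\big(\nu_Y|_{\{n>k\}}\big).
\end{equation}
It is absolutely continuous and has positive exponent. Some iterate maps $Y$ diffeomorphically over $0$, so the density of $\nu$ is bounded below near $0$.

It follows that the ergodic measures obtained from different closed classes are not mutually singular, and so they coincide. Almost every point of $I$ eventually visits the interval $Y$ chosen in one of these classes, and is therefore generic for $\nu$. This proves uniqueness.
\end{proof}

Put $R=R_h\circ\Phi$ on $h(Y)$. Let $S^t$ be the suspension semiflow of $\Phi$ on $Y^R=\{(x,u):0\le u<R(x)\}$, and let $\hat\nu$ be the normalization of $\nu_Y\times\Leb$. For a function $v$ on $Y^R$, let $\|v\|_*$ be the sum, over $j=0,1,2$, of the supremum of $|\partial_u^jv|$ and of its Lipschitz constant in $x$. We consider the following uniform non-integrability condition.
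\begin{itemize}
\item[(UNI)] There is $D>0$ such that, for all large $k$, two inverse branches $h_1,h_2$ of $\Phi^k$ satisfy $\inf_Y|R_{h_1}'-R_{h_2}'|\ge D$.
\end{itemize}

\begin{thm}[{\cite[Theorem 2.1]{AM}}]\label{t:AM}
Let $\Phi$ be a full branch map of an interval $Y$, with inverse branches $\cH$ satisfying \textup{(a)}, and let $\inf R>0$. Suppose that $|(R\circ h)'|\le C$ for $h\in\cH$, that $\sum_{h\in\cH}e^{\eps\sup R\circ h}\sup|h'|<\infty$ for some $\eps>0$, and that \textup{(UNI)} holds. Then there are $C,\gamma_0>0$ such that, for $t>0$,
\[
\Big|\int v\cdot(w\circ S^t)\,d\hat\nu-\int v\,d\hat\nu\int w\,d\hat\nu\Big|\le Ce^{-\gamma_0t}\|v\|_*\|w\|_\infty.
\]
\end{thm}

Proposition \ref{p:ind} supplies all the hypotheses except (UNI).

\section{The non-integrability condition}\label{s:uni}

\begin{prop}\label{p:uni}
Assume \textup{(ES)}. If \textup{(UNI)} fails, then the flow is exceptional.
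\end{prop}

We assume in this section that (UNI) fails. For an inverse branch $g$ of $T$, of any order, and a function $\psi$ on its range, put
\[
\Gamma_g\psi=R_g'+(\psi\circ g)\,g'.
\]
Then $\Gamma_{g_1\circ g_2}=\Gamma_{g_2}\Gamma_{g_1}$. Let $\cH^*$ be the set of finite compositions of elements of $\cH$. Every open subinterval of $Y$ contains $w(\widehat Y)$ for some $w\in\cH^*$, since almost every point lies in $w(Y)$ for arbitrarily long compositions $w$.

\begin{lemma}\label{l:fix}
There is $\psi\in C(\overline Y)$ with $\Gamma_w\psi=\psi$ for all $w\in\cH^*$.
\end{lemma}

\begin{proof}
For $h\in\cH$, the map $\Gamma_h$ is a contraction of $C(\overline Y)$. Let $\psi_h$ be its fixed point. Suppose that $\psi_{h_1}\ne\psi_{h_2}$, and choose $w\in\cH^*$ such that they differ at every point of $w(\overline Y)$. The maps $h_1^k\circ w$ and $h_2^k\circ w$ are inverse branches of the same iterate of $\Phi$. As $k\to\infty$,
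\[
R'_{h_1^k\circ w}-R'_{h_2^k\circ w}=\Gamma_w\Gamma_{h_1}^k0-\Gamma_w\Gamma_{h_2}^k0\longrightarrow\big((\psi_{h_1}-\psi_{h_2})\circ w\big)\,w'
\]
uniformly. The limit is bounded away from zero, which gives (UNI). Hence all the $\psi_h$ coincide.
\end{proof}

The family $\cH^*$ need not contain all returns of $T$ to $Y$. A counting argument extends the identity to the others.

\begin{lemma}\label{l:all}
If $g$ is an inverse branch from a subinterval of $Y$ into $Y$, then $\Gamma_g\psi=\psi$ on its domain.
\end{lemma}

\begin{proof}
Write $\Delta_g=\Gamma_g\psi-\psi$. For $w,\tilde w\in\cH^*$, wherever the composition is defined,
\begin{equation}\label{eq:defect}
\Delta_{w\circ g\circ\tilde w}=(\Delta_g\circ\tilde w)\,\tilde w'.
\end{equation}
Suppose that $\Delta_g\not\equiv0$. After precomposing with an element of $\cH^*$, we may assume that $g$ maps $\widehat Y$ into $Y$ and that $|\Delta_g|\asymp1$ on $Y$. Let $k=n(g)$.

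We claim that an inverse branch $f$ of given order has a bounded number of factorizations $f=w\circ g\circ\tilde w$. Take two of them, with $j=n(\tilde w_2)-n(\tilde w_1)\ge0$. By \eqref{eq:defect}, $|\tilde w_1'|\asymp|\tilde w_2'|$ on $Y$. On the other hand,
\[
\tilde w_2=q\circ\tilde w_1,\qquad q=T^{n(w_2)+k}\circ w_1\circ g,
\]
and $q$ is an inverse branch of order $j$ defined on $\widehat Y$. By \eqref{eq:contr}, $j$ is bounded. The order $n(\tilde w)$ determines the factorization, since distinct elements of $\cH^*$ of the same order have disjoint images of $Y$. This proves the claim.

More generally, any two distinct inverse branches on $Y$ of the same order have disjoint images. Using the claim and bounded distortion, we obtain
\[
\Big(\sum_{w\in\cH^*,\ n(w)\le N}|w(Y)|\Big)^2\le C\sum_{n(w),\,n(\tilde w)\le N}|w\circ g\circ\tilde w(Y)|\le C(2N+k+1).
\]
But the total inducing time of $m$ iterates of $\Phi$ has mean at most $Cm$. By Markov's inequality, for each $1\le m\le cN$ the compositions of length $m$ contribute at least $|Y|/2$ to the sum on the left. The left side is thus at least $cN^2$ for large $N$, a contradiction.
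\end{proof}

\begin{proof}[Proof of Proposition \ref{p:uni}]
Let $O$ be the union of the domains of all inverse branches with values in $Y$. It is open, and $T(O\setminus\{0\})\subset O$. On the domain of such a branch $g$, put $\varphi=\Gamma_g\psi$.

We check that $\varphi$ is well defined. Let $g_1,g_2$ be two such branches on the same interval. Almost every $x$ in this interval has an iterate in $Y$. So there is an inverse branch $g$ from a subinterval of $Y$ onto a small neighbourhood of $x$. By Lemma \ref{l:all},
\[
\Gamma_g\Gamma_{g_1}\psi=\psi=\Gamma_g\Gamma_{g_2}\psi.
\]
Hence $\Gamma_{g_1}\psi=\Gamma_{g_2}\psi$ near $x$, and everywhere by continuity. Thus $\varphi$ is continuous on $O$, and
\begin{equation}\label{eq:cohom}
\varphi(Tx)\,T'(x)=\varphi(x)+\tau'(x),\qquad x\in O\setminus\{0\}.
\end{equation}

Let $K\ni0$ and its first return map $T_K$ be given by Lemma \ref{l:open}. Call an end of an open interval $J\subset O$ \emph{singular} if $\varphi|_J$ is unbounded near it. A singular end is not in $O$; in particular it is not $0$. Since $T'$ is bounded, \eqref{eq:cohom} has two consequences for $J\subset O\setminus\{0\}$.
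\begin{itemize}
\item $T$ sends singular ends of $J$ to singular ends of $TJ$, because $\tau'$ is bounded away from $0$.
\item If $0$ is an end of $J$, then $T$ sends it to a singular end of $TJ$, because $\varphi$ is bounded near $0$ and $\tau'$ is not.
\end{itemize}

So $T_K(0^+)$ and $T_K(0^-)$ are singular ends of subintervals of $K$, and hence are singular ends of $K$. In particular, one of $K_\pm$, say $K_+$, has a singular outer end. Then both ends of $T_K(K_+)$ are singular. It follows that $T_K(K_+)=K$ and that both ends of $K$ are singular. The same argument now gives $T_K(K_-)=K$.

Let $\Psi$ be a primitive of $\varphi$ on $K$. Iterating \eqref{eq:cohom}, we find that $\tau_K-\Psi\circ T_K+\Psi$ has zero derivative on $K_\pm$. This is \eqref{eq:exc}.
\end{proof}

\section{Decay of correlations for the flow: proof of Theorems \ref{A} and \ref{B}}\label{s:decay}

\subsection{From the semiflow to the flow}

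\begin{prop}\label{p:mix}
If \textup{(ES)} holds and the flow is not exceptional, then \eqref{eq:decay} holds.
\end{prop}

\begin{proof}
By Propositions \ref{p:ind} and \ref{p:uni}, Theorem \ref{t:AM} applies. Let $\|f\|_{C^\alpha},\|g\|_{C^\alpha}\le1$, and let $N\ge0$ be a parameter to be chosen. Define $\pi:Y^R\to\R^3$ by $\pi(x,u)=X^u(x,0)$.

For a bounded continuous function $\phi$, let $\osc_N\phi$ be the supremum of $|\phi(X^up)-\phi(X^up')|$ over $u\ge N$ and over $p,p'$ in the same vertical segment of $\Sigma$. Write $\int\phi\,d\mu=\int\phi\circ X^N\,d\mu$ as an integral over the suspension of $F$, and use \eqref{eq:nu}. Moving points along the vertical segments, we get
\begin{equation}\label{eq:osc}
\Big|\int\phi\,d\mu-\int\phi\circ X^N\circ\pi\,d\hat\nu\Big|\le2\osc_N\phi.
\end{equation}
By (L3), the oscillations of $f$, $g$ and $f\cdot(g\circ X^t)$ are at most $Ce^{-cN}$, uniformly in $t\ge0$.

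The points $X^t\pi(z)$ and $\pi(S^tz)$ are images, under the same time $u\geq 0$ of the flow, of two points of one vertical segment. So, with $v_0=f\circ X^N\circ\pi$ and $w=g\circ X^N\circ\pi$, the correlation in \eqref{eq:decay} equals
\begin{equation}\label{eq:red}
\int v_0\cdot(w\circ S^t)\,d\hat\nu-\int v_0\,d\hat\nu\int w\,d\hat\nu+O(e^{-cN}).
\end{equation}

Since $R$ is unbounded, $v_0$ need not be H\"older on $Y^R$, and we truncate it. Mollify $f$ at scale $e^{-N}$ to obtain $f_N$ with $\|f-f_N\|_\infty\le e^{-\alpha N}$ and $\|f_N\|_{C^3}\le Ce^{3N}$. Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
\[
\chi(x,u)=1_{\{n(x)\le N\}}\,\beta\big(e^N\dist(\Phi x,\partial Y)\big)\,\beta(e^Nu)\,\beta\big(e^N(R(x)-u)\big),
\]
and let $v=\chi\cdot(f_N\circ X^N\circ\pi)$. By Proposition \ref{p:ind}(b) and (c),
\[
\|v-v_0\|_{L^1(\hat\nu)}\le Ce^{-cN}.
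\]

The function $v$ is compactly supported in the interiors of finitely many columns of $Y^R$. On these columns $u\le CN$, $|\Phi'|\le M^N$ and $|R'|\le CM^N$. Also $X^{N+u}$ has Lipschitz constant at most $e^{CN}$ there. The derivatives $\partial_u^j(f_N\circ X^N\circ\pi)$ equal $(\mathcal L_X^jf_N)\circ X^N\circ\pi$, where $\mathcal L_X$ is differentiation along $X$. Hence $\|v\|_*\le Ce^{A_1N}$ for a constant $A_1$.

By Theorem \ref{t:AM}, the quantity \eqref{eq:red} is $O(e^{A_1N-\gamma_0t}+e^{-cN})$. Take $N=\gamma_0t/(2A_1)$.
\end{proof}

\begin{remark}
The proof uses only that $g$ is bounded and that $\osc_Ng\le Ce^{-cN}$. These bounds are uniform for the products $g_1\cdot(g_2\circ X^{t_2})\cdots(g_k\circ X^{t_k})$ of $k$ given H\"older functions, with $t_i\ge0$. By induction, the flow is exponentially mixing of all orders.
\end{remark}

\subsection{Exceptional flows}
That locally constant return times obstruct exponential mixing goes back to Ruelle \cite{Ru}. Here there is a direct argument.

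\begin{prop}\label{p:exc}
If \textup{(ES)} holds and the flow is exceptional, then \eqref{eq:decay} fails for Lipschitz observables.
\end{prop}

\begin{proof}
Let $J=(-\delta/2,\delta/2)\subset K$. Suppose that an orbit goes from $B_J$ to $B_J$ in time $t\in[N,N+1]$. Sum \eqref{eq:exc} along the orbit, and use that $\Psi$ is Lipschitz near $0$. We find that $t$ is within $C\delta$ of a number $m_+t_++m_-t_-$, with integers $0\le m_\pm\le CN$.

There are at most $CN^2$ such numbers. For $\delta=cN^{-2}$, some $t\in[N,N+1]$ therefore satisfies $f_J\cdot(f_J\circ X^t)=0$. The density of $\nu$ is bounded below near $0$, so by \eqref{eq:test} the correlation at this time has modulus at least $c\delta^4$. Then \eqref{eq:decay} would give $\delta^6\le Ce^{-\gamma N}$, which is false for large $N$.
\end{proof}

\subsection{Necessity of exponential shrinking}
Assume now that $T$ is transitive: for any two open intervals, some iterate of the first meets the second. Then there are no homtervals. Indeed, a maximal homterval would have to return into itself, and its first return map would be both monotone and transitive.

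\begin{lemma}\label{l:dens}
If $\nu$ is an ergodic absolutely continuous invariant probability with positive Lyapunov exponent, then $\nu\ge c\Leb$ on $I$.
\end{lemma}

\begin{proof}
Dobbs \cite{Db} proved that the density of such a measure is bounded below on some open interval. His theorem covers maps with finitely many branches, each a diffeomorphism whose derivative is H\"older and tends to $0$ at both ends. By Lemma \ref{l:local}, $T$ becomes such a map after its branches are prolonged slightly beyond $\partial I$.

Let $O$ be the set of interior points near which the density is bounded below. Since $|T'|\le M$, we have $T(O\setminus\{0\})\subset O$. By Lemma \ref{l:open}, the forward orbit of the central component $K$ lies in a finite union of intervals contained in $O$. This orbit is dense, so $I\setminus O$ is finite. In particular $\nu$ has full support.

A \emph{side} is a point of $I$ together with a direction pointing into $I$. The map $T$ acts on sides, and this action is onto by transitivity. Call a side \emph{bad} if the density is not bounded below on any corresponding one-sided neighbourhood. There are finitely many bad sides, and every preimage of a bad side is bad. Hence each bad side $e$ is periodic, of period $q$ say, and is its own unique preimage under $T^q$.

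For a short one-sided neighbourhood $J$ of $e$, the set $T^{-q}J$ is then also a one-sided neighbourhood of $e$, up to finitely many points. The two have the same $\nu$-measure, so they coincide. As this holds for all short $J$, the map $T^q$ is the identity near $e$, which gives a homterval. So there are no bad sides, and the lemma follows by compactness.
\end{proof}

\begin{prop}\label{p:conv}
If $T$ is transitive and an SRB measure satisfies \eqref{eq:decay}, then \textup{(ES)} holds.
\end{prop}

\begin{proof}
Let $J,J'\subset I$ have the same small length $\delta$. By Lemma \ref{l:dens} and \eqref{eq:test}, the integrals of $f_J$ and $f_{J'}$ are at least $c\delta^2$. So \eqref{eq:decay} gives $\int f_J\cdot(f_{J'}\circ X^t)\,d\mu>0$ for $t=C\log(1/\delta)$. Since $\tau\ge\tau_0$, some $T^kJ$ with $k\le N(\delta):=C_1\log(1/\delta)$ meets $J'$.

Suppose that $J$ lies in a cylinder of order at least $N(\delta)$. Then the sets $T^kJ$, $k\le N(\delta)$, are intervals, and their union meets every interval of length $\delta$. If $\delta$ is below some constant $\delta_*$, one of them has length at least $1/(2N(\delta)+2)\ge\sqrt\delta$.

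Let $n^*(\delta)$ be the largest order of a cylinder of length at least $\delta$. It is finite because there are no homtervals. We have shown that
\[
n^*(\delta)\le C_1\log(1/\delta)+n^*(\sqrt\delta)\qquad\text{for }\delta<\delta_*.
\]
Iterating, we obtain $n^*(\delta)\le2C_1\log(1/\delta)+n^*(\delta_*)$. This is (ES).
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Part (1) of Theorem \ref{B} follows from Propositions \ref{p:ind}, \ref{p:mix} and \ref{p:exc}. Part (2) is Proposition \ref{p:conv}, and part (3) is Proposition \ref{p:ES}. For $a\in E$, condition (CE) holds and the critical orbits are infinite, so the flow is not exceptional. Theorem \ref{A} follows.
\end{proof}

\section{Logarithm law at the singularity: proof of Theorem \ref{C}}\label{s:log}

We first estimate $\nu$ near the discontinuity.

\begin{lemma}\label{l:nu0}
Assume \textup{(CE)}. For every $\eps\in(0,1)$ there is $C_\eps$ such that $c\delta\le\nu(-\delta,\delta)\le C_\eps\delta^{1-\eps}$ for small $\delta$.
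\end{lemma}

\begin{proof}
The lower bound is part of Proposition \ref{p:ind}. For the upper bound, repeat Step 1 of its proof with $L$ so large that $4^{1/L}\theta^\eps<1$. By bounded distortion, the images of Lebesgue measure under the iterates of $\Phi_1$ have uniformly bounded densities. So $\Phi_1$ has an invariant probability with bounded density.

Spreading this measure as in \eqref{eq:nu} gives $\nu$, by uniqueness. Therefore
\[
\nu(-\delta,\delta)\le C\sum_{k\ge0}\ \sum_{\omega\text{ active at time }k}|\omega\cap T^{-k}(-\delta,\delta)|.
\]
By Lemma \ref{l:lip} and (ES), each term is at most $\min(A\delta,C\theta^k)\le C\delta^{1-\eps}\theta^{\eps k}$. Now use \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $\delta=r^{1+1/s}$. By Lemma \ref{l:close} below,
\[
c\,\nu(-c\delta,c\delta)\le\mu(B_r(\sigma))\le C\int_{|x|\le C\delta}\tau\,d\nu.
\]
By Lemmas \ref{l:local} and \ref{l:nu0}, summing over dyadic intervals, both sides are $\delta^{1+o(1)}$. Hence $d_\mu(\sigma)=1+1/s$.

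We now use a theorem of Galatolo \cite{Ga}. If a map has superpolynomial decay of correlations for Lipschitz observables and $d_\mu(p_0)$ exists, then its hitting time $N_r(p)$ of $B_r(p_0)$ satisfies
\[
\lim_{r\to0}\frac{\log N_r(p)}{-\log r}=d_\mu(p_0)\qquad\text{for $\mu$-almost every }p.
\]
By Theorem \ref{B}, this applies to the time-one map $X^1$ with $p_0=\sigma$. Since $\sigma$ is fixed by the flow, $X^uB_r(\sigma)\subset B_{Cr}(\sigma)$ for $0\le u\le1$. Thus $N_{Cr}(p)-1\le\mathsf t_r(p,\sigma)\le N_r(p)$, and the theorem follows.
\end{proof}

\section{Appendix: linearization of the quotient flow}\label{s:app}

In a $C^3$ chart at $\sigma$ which straightens the foliation, $X$ projects to a planar $C^2$ vector field with a saddle of eigenvalues $\lambda_1,\lambda_3$. By a theorem of Hartman \cite{Ha} (see also \cite{CS}), a planar $C^2$ saddle is $C^1$ linearizable, with no non-resonance condition. After rescaling, we obtain $C^1$ coordinates $(\xi,\zeta)\in[-1,1]^2$ on the local leaf space in which
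\[
\dot\xi=\lambda_1\xi,\qquad\dot\zeta=\lambda_3\zeta.
\]

\begin{proof}[Proof of Lemma \ref{l:local}]
It suffices to consider small $x$. The leaf $\{x\}\times I$ reaches $\zeta=1$ at a point $\xi=\xi_0(x)$, after a time $a(x)$. Both functions are $C^1$, with $\xi_0(0)=0$ and $\xi_0'(0)\ne0$.

After a further time $-\lambda_1^{-1}\log|\xi_0|$, the leaf reaches $|\xi|=1$ at $\zeta=|\xi_0|^s$. The passage from there to $\Sigma$ follows an unstable separatrix. It is given by a $C^1$ local diffeomorphism $q_\pm(\zeta)$ and takes a $C^1$ time $a_\pm(\zeta)$. Thus
\[
T=q_\pm(|\xi_0|^s),\qquad\tau=a-\lambda_1^{-1}\log|\xi_0|+a_\pm(|\xi_0|^s).
\]
These formulas give the estimates for $T'$, $\tau$ and $\tau'$.

Finally, $\phi=|T'|^{-1/2}$ is convex on each branch, and $\phi\asymp|x|^{-(s-1)/2}$. Comparing $\phi'(x)$ with the difference quotients between $x/2$ and $x$, and between $x$ and $2x$, we get $|\phi'|\le C\phi/|x|$. This is the bound on $T''/T'$.
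\end{proof}

\begin{lemma}\label{l:close}
Let $r$ be small. Before its first return to $\Sigma$, the orbit of $(x,y)$ meets $B_r(\sigma)$ only if $|x|\le Cr^{1+1/s}$. It spends at least one unit of time in this ball if $0<|x|\le cr^{1+1/s}$.
\end{lemma}

\begin{proof}
Only the passage through the chart matters, since the other parts of these orbit segments stay away from $\sigma$. During this passage $\xi=\xi_0e^{\lambda_1t}$ and $\zeta=e^{\lambda_3t}$.

Let $\eta$ be the coordinate along the leaves. Fix $\lambda'\in(\lambda_2,\lambda_3)$. If the chart is small, then $\frac{d}{dt}|\eta|\le\lambda'|\eta|+C(|\xi|+\zeta)$. Integrating, we get $|\eta|\le C(|\xi|+\zeta)$. The distance to $\sigma$ is therefore comparable to
\[
|x|e^{\lambda_1t}+e^{-s\lambda_1t}.
\]
The minimum of this expression is comparable to $|x|^{s/(1+s)}$, and the expression stays comparable to its minimum for a unit of time.
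\end{proof}

\end{document}
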